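# Local embeddability of CR hypersurfaces in dimension five and under condition Y(1)

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that every smooth strictly pseudoconvex CR manifold of dimension five is locally embeddable in $\mathbb C^3$. This is the case left open by Kuranishi, Akahori and Webster. We also prove local embeddability whenever the Levi form has two positive and two negative eigenvalues. Together with the classical counterexamples, this determines exactly which nondegenerate Levi signatures force local embeddability.

## 1. Introduction

Smooth means $C^\infty$. A *CR manifold* is a manifold $M$ of dimension $2n-1$ with an involutive subbundle $T^{0,1}M\subset\mathbb CTM$ of rank $n-1$ that meets its conjugate trivially. It is *embeddable at* $x_0$ if $n$ smooth CR functions embed a neighbourhood of $x_0$ in $\mathbb C^n$.

### Previous results

- Strictly pseudoconvex CR manifolds are locally embeddable in dimension $\ge9$ (Kuranishi [12]) and in dimension $\ge 7$ (Akahori [1], Webster [16]). In dimension five this was known for compact $M$ (Boutet de Monvel [2]).
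- Catlin [4] extended CR structures to a complex structure on any side whose Levi form has three positive eigenvalues. This gives embeddability when there are three eigenvalues of each sign, and for pseudoconvex $M$ of Levi rank $\ge3$. Cho [5] treated pseudoconvex $M$ of finite type and dimension $\ge7$ with at most one degenerate eigenvalue.
- There are non-embeddable structures of every signature $(1,b)$ (Nirenberg [15], Jacobowitz–Treves [11]).

To my knowledge, dimension five and the signatures $(2,b)$, $b\ge2$, have remained open. The local homotopy formula on which Webster's proof rests does not exist in dimension five (Nagel–Rosay [13]).

### New results

**Theorem 1.** *A smooth CR manifold $M$ is embeddable at $x_0$ in each of the following cases.*

*(a) $M$ is pseudoconvex near $x_0$, and its Levi form has rank at least two at $x_0$.*

*(b) The Levi form at $x_0$ has at least two positive and at least two negative eigenvalues.*

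Case (a) includes all strictly pseudoconvex five-manifolds. The two cases together cover Kohn's condition Y(1). With [11, 15] we obtain:

**Corollary 2.** *All smooth Levi-nondegenerate CR manifolds of signature $(a,b)$ are locally embeddable if and only if $a\ne1$ and $b\ne1$.*

The main step lowers Catlin's three eigenvalues to two. For a hypersurface $M=\{r=0\}$ with $dr\neq0$, the *Levi form of the side* $\{r>0\}$ is $-\partial\bar\partial r$ on $T^{1,0}M$. It is positive for a strictly pseudoconvex side.

**Theorem 3.** *Let $J$ be a smooth almost complex structure near $x_0\in M=\{r=0\}\subset\mathbb R^{2n}$ whose Nijenhuis tensor vanishes to infinite order on $M$. Suppose the Levi form of $\{r>0\}$ has at least two positive eigenvalues at $x_0$. Then near $x_0$ there is a smooth almost complex structure that equals $J$ on $\{r\le0\}$ and has vanishing Nijenhuis tensor on $\{r\ge0\}$.*

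The number two is sharp. With one eigenvalue, the argument of Section 2 would embed the examples of [11, 15].

**Corollary 4.** *A formally integrable almost complex structure, smooth up to the boundary, has holomorphic coordinates smooth up to the boundary near any boundary point with at least two negative Levi eigenvalues.*

**Corollary 5.** *Under the hypotheses of Theorem 1, every smooth CR vector bundle over $M$ has a CR frame near $x_0$.*

Corollary 4 fails with one negative eigenvalue (Hill [9]). Webster [18] proved Corollary 5 for strictly pseudoconvex $M$ of dimension $\ge7$.

### Method

The starting point is the idea of Gong and Shi [7], who build on work of Polyakov. Where no local homotopy formula exists, they use an approximate one, which needs no Levi condition in the next degree, and they remove its remainder afterwards. Their remainder is compact, and they remove it globally by Fredholm theory.

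In our local problem we make the remainder exponentially small instead. If a $(0,2)$-form $f$ has size $e^{-\theta}$ and $\bar\partial f$ has size $e^{-2\theta}$, we write
$$f=\bar\partial u+\text{remainder},$$
with $u$ of size $e^{-\theta}$ and remainder of size $e^{-2\theta}$. This uses no estimate in degree three. The remainder is as small as the quadratic error in Newton's method, so we can iterate, doubling the exponent at each step.

The strategy of one-sided extension is Catlin's [4]. The weighted estimates, and the use of steep weights to localize, follow Hörmander [10]. Avoiding smoothing operators by interior ellipticity follows Webster [17].

Besides standard elliptic theory, we use the Newlander–Nirenberg theorem [14] and the following boundary version.

**Boundary theorem** (Catlin [3]). *A formally integrable almost complex structure, smooth up to a smooth pseudoconvex boundary, has holomorphic coordinates smooth up to the boundary near each boundary point.*

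For dimension five only the strictly pseudoconvex case is needed. That case is also proved in [8] and [6, Theorem 1.2].

## 2. Deductions from Theorem 3

**Proof of Theorem 1.** We first recall the standard formal extension. Let $L_1,\dots,L_{n-1}$ be a local frame of $T^{0,1}M$, and let $V$ be a real vector field transverse to the complex tangent spaces. By Borel's lemma there are vector fields $L_j(t)$ on $M$, smooth in $t\in\mathbb R$, with Taylor series $e^{-it\operatorname{ad}V}L_j$ at $t=0$.

Near $M\times\{0\}$, the fields $L_j(t)$ and $Z=\partial_t+iV$ span the $(0,1)$-bundle of an almost complex structure $J$ inducing the given CR structure. We have $[Z,L_j(t)]=O(t^\infty)$. If $[L_j,L_k]=\sum c_{jk}^lL_l$, then as formal series
$$[L_j(t),L_k(t)]=\sum (e^{-itV}c^l_{jk})L_l(t).$$
So the Nijenhuis tensor of $J$ vanishes to infinite order on $M$.

In case (a), apply Theorem 3 on the pseudoconvex side, and then the boundary theorem. In case (b), apply Theorem 3 to one side and then to the other, and use the Newlander–Nirenberg theorem. In both cases the holomorphic coordinates restrict to a CR embedding of $M$. ∎

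**Proof of Corollary 4.** Extend the structure smoothly across the boundary. Its Nijenhuis tensor vanishes to infinite order there, and the new side has two positive eigenvalues. Apply Theorem 3 and the Newlander–Nirenberg theorem. ∎

**Proof of Corollary 5.** Locally the bundle is given by $\bar\partial_b+\alpha$ on $M\times\mathbb C^m$, with $\bar\partial_b\alpha+\alpha\wedge\alpha=0$. The fields $\partial/\partial\bar w_i$ and $L-(\alpha(L)w)\cdot\partial_w$, for $L\in T^{0,1}M$, define a CR structure on $M\times\mathbb C^m$. Its Levi form is the pullback of that of $M$, so Theorem 1 embeds it near $(x_0,0)$.

The embedding is holomorphic in $w$. Choose $m$ of its components, forming a vector $Z$, such that $G(x)=\partial_wZ(x,0)$ is invertible. Differentiating the CR equations in $w$ gives $LG=G\alpha(L)$. The columns of $G^{-1}$ are therefore a CR frame. ∎

The rest of the paper proves Theorem 3. Its hypothesis implies $n\ge3$.

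## 3. The deformation operator

A *$q$-form* will mean a $(0,q)$-form on an open subset of $\mathbb C^n$ with values in the standard $(1,0)$-vectors. The basis $d\bar z_I\otimes\partial_j$ is declared orthonormal. We write $\|\cdot\|$ for the Lebesgue $L^2$ norm and $*$ for formal adjoints. The operators $\omega_k=d\bar z_k\wedge$ satisfy $\omega_j^*\omega_k+\omega_k\omega_j^*=\delta_{jk}$.

Call a smooth 1-form $A$ *small* if $|A|+|\nabla A|+|\nabla^2A|\le\varepsilon_0$ everywhere, where $\varepsilon_0$ is a sufficiently small constant. It defines an almost complex structure with $(0,1)$-fields
$$X_k=\partial_{\bar k}+\sum_jA^j_k\partial_j .$$
The bracket with $X_k$ preserves standard $(1,0)$-fields, and $[X_j,X_k]$ is such a field. Letting brackets act on the vector coefficients of forms, put
$$Dv=D_Av=\sum_k\omega_k[X_k,v],\qquad \mathcal N=\mathcal N(A)=\sum_{j<k}\omega_j\omega_k[X_j,X_k].$$
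The 2-form $\mathcal N$ represents the Nijenhuis tensor. The Jacobi identity and bilinearity give
$$D\mathcal N=0,\qquad D^2v=\sum_{j<k}\omega_j\omega_k[\mathcal N_{jk},v],\tag{1}$$
$$\mathcal N(A+\xi)=\mathcal N(A)+D\xi+Q(\xi),\qquad Q(\xi)=\sum_{j<k}\omega_j\omega_k[\xi_j,\xi_k].\tag{2}$$

Componentwise, $D=\sum\omega_kX_k$ plus a term of order zero that is linear in $\nabla A$. For compactly supported $y$ we have $\|\nabla y\|^2=4(\|\bar\partial y\|^2+\|\bar\partial^*y\|^2)$. Hence, for small $A$,
$$\|\nabla y\|\le C(\|Dy\|+\|D^*y\|+\|y\|).\tag{3}$$

For a real function $\phi$ put
$$\sigma(\phi)=[D,\phi]=\sum (X_k\phi)\omega_k,\qquad D_\phi=e^\phi De^{-\phi}=D-\sigma(\phi).$$
Write $[\bar X_j,X_k]=\sum_l(a_{jk}^lX_l+b_{jk}^l\bar X_l)$ and define
$$\phi_{jk}=\bar X_jX_k\phi+X_k\bar X_j\phi-\sum_l(a^l_{jk}X_l\phi-b^l_{jk}\bar X_l\phi),\qquad
\mathcal L_\phi(v)=\operatorname{Re}\sum_{j,k}\phi_{jk}\langle\omega_kv,\omega_jv\rangle .$$
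If $A=0$ and $v$ is a $q$-form, then $\mathcal L_\phi(v)$ is at least $2|v|^2$ times the sum of the $n-q$ smallest eigenvalues of the complex Hessian of $\phi$. For every $A$ and every real function $\Gamma$ we have the chain rule
$$\mathcal L_{\Gamma(\phi^1,\dots,\phi^m)}(v)=\sum_a\Gamma_a\mathcal L_{\phi^a}(v)+2\sum_{a,b}\Gamma_{ab}\operatorname{Re}\langle\sigma(\phi^a)v,\sigma(\phi^b)v\rangle.\tag{4}$$

The basic inequality does not require integrability.

**Lemma 6.** *For small $A$, smooth real $\phi$, and smooth compactly supported $y$,*
$$\int\mathcal L_\phi(y)\le2\|D_\phi y\|^2+2\|D_\phi^*y\|^2+C\|y\|^2,$$
*where $C$ depends only on $n$.*

*Proof.* Let $Y_k=X_k-(X_k\phi)$ and $P=\sum\omega_kY_k$. Then $Y_j^*=-\bar X_j-(\bar X_j\phi)-\operatorname{div}\bar X_j$, and direct computation gives
$$P^*P+PP^*=\sum_kY_kY_k^*+\sum_{j,k}\omega_j^*\omega_k[Y_j^*,Y_k],$$
$$[Y_j^*,Y_k]=\phi_{jk}-\sum_la^l_{jk}Y_l+\sum_lb^l_{jk}Y_l^*+O(1).$$
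The last term is a bounded function independent of $\phi$. Pair with $y$ and integrate the $Y_l$ terms by parts. Since $a^l_{jk}$, $b^l_{jk}$ and their first derivatives are bounded,
$$\|Py\|^2+\|P^*y\|^2\ge\int\mathcal L_\phi(y)+\sum_l\big(\|Y_l^*y\|^2-C\|Y_l^*y\|\,\|y\|\big)-C\|y\|^2 .$$
The sum is at least $-C\|y\|^2$. Finally, $D_\phi-P$ is bounded, of order zero, and independent of $\phi$. ∎

## 4. The domain and the weights

### Normalization

This step is standard; compare [6, §2]. Take $x_0=0$ and linear coordinates with $A(0)=0$. Since $\mathcal N(0)=0$, the linear part of $A$ equals $\bar\partial P$ for a quadratic map $P$. In the coordinates $z-P(z)$ we have $A=O(|z|^2)$.

Holomorphic changes of coordinates preserve this property. Writing $z=(z',z_n)$, we can therefore arrange
$$r=r^0+O(|z'||z_n|+|z_n|^2+|z|^3),\qquad r^0=\operatorname{Im}z_n-\sum_{j<n}\ell_j|z_j|^2,$$
with $\ell_1=\ell_2=1$ and $|\ell_j|\le1/(2n)$ for the other $j$.

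Pull back by $(z',z_n)\mapsto(\lambda z',\lambda^2z_n)$ and divide $r$ by $\lambda^2$. The resulting $A^\lambda$ and $r^\lambda$ satisfy $A^\lambda=O(\lambda)$ and $r^\lambda=r^0+O(\lambda)$ in every $C^m$ norm on compact sets. It suffices to prove the theorem for one $\lambda>0$.

For a small $d\in(0,1)$ set
$$\rho_1=r^\lambda-2(r^\lambda)^2,\qquad\rho_2=d^2-|z|^2,\qquad\psi=-\rho_1+\frac{d^2/2-|z|^2}{4n}.$$
For $\lambda=0$, the complex Hessian of $-\rho_1$ at $0$ has eigenvalues $\ell_1,\dots,\ell_{n-1},1$. Three of these equal $1$, so any $n-2$ or more of them have sum greater than $1/2$. For $\psi$ the corresponding sums exceed $1/4$.

By continuity we can fix $d,\varepsilon_0,\lambda_0$ with the following property. For $\lambda\le\lambda_0$, $|z|\le d$ and small $A$, we have $|r^\lambda|<1/4$ and
$$\mathcal L_{-\rho_1}(v),\ \mathcal L_{-\rho_2}(v),\ \mathcal L_\psi(v)\ \ge\ \tfrac14|v|^2\qquad(\deg v\le2).\tag{5}$$
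This is the only use of the Levi hypothesis. From now on, inequalities for $\mathcal L$ refer to degrees at most two. **All constants below are independent of $\lambda\le\lambda_0$ and of the small form $A$, unless a dependence is indicated.**

Let
$$\Omega=\{|z|<d,\ r^\lambda>0\},\qquad\rho=\frac{\rho_1\rho_2}{\rho_1+\rho_2}.$$
All forms and norms are now taken on $\Omega$. There
$$\tfrac12\min(\rho_1,\rho_2)\le\rho\le\min(\rho_1,\rho_2)\le1,\qquad\rho\le C\operatorname{dist}(\cdot,\partial\Omega),\qquad|\partial^\alpha\rho|\le C_\alpha\rho^{1-|\alpha|}.$$
The function $ab/(a+b)$ is concave. Its partial derivatives are positive and have sum at least $1/2$. So (4) and (5) give
$$\mathcal L_{-\rho}(v)\ge\frac{|v|^2}8,\qquad\mathcal L_{-\log\rho}(v)\ge\frac{|v|^2}{8\rho}+\frac{2|\sigma(\rho)v|^2}{\rho^2}.\tag{6}$$

Put $c_*=\psi(0)=d^2/(8n)$. On $\Omega\cap\{\psi\ge-c_*/2\}$ we have $\rho_2\ge d^2/4$, so $\rho$ is comparable to $\rho_1$ there.

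### A weight that enforces flatness

Fix two smooth nondecreasing functions on $\mathbb R$:

- a cutoff $\chi$, equal to $0$ on $(-\infty,-1]$ and to $1$ on $[0,\infty)$;
- a convex function $\beta$, equal to $0$ on $(-\infty,0]$ and to $t-1$ on $[2,\infty)$.

The form $\mathcal N^\lambda=\mathcal N(A^\lambda)$ is $O(\lambda)$ in every $C^m$ norm and is flat on $\{r^\lambda=0\}$. By Taylor's theorem, $|\partial^\alpha\mathcal N^\lambda|\le\lambda C_m\rho_1^m$ for $|\alpha|\le m$. Choose an increasing sequence $t_m\ge\max(m,\log C_{m+1})$ and set
$$\kappa(t)=\tfrac12\sum_{m\ge1}\beta(t-t_m),\qquad K=\kappa(-\log\rho_1)\ge0.$$
The function $\kappa$ is convex, nondecreasing and superlinear. Each of its derivatives of positive order is $O(t)$.

If $t=-\log\rho_1\in[t_m,t_{m+1}]$ and $|\alpha|\le m$, then $2K\le mt$ and $|\partial^\alpha\mathcal N^\lambda|\le\lambda e^{-mt}$. Consequently, for all $\alpha$ and $m$,
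$$\mathcal L_K\ge0,\qquad|\partial^\alpha K|\le C_\alpha\rho_1^{-|\alpha|-1},\qquad e^{-K}\le C_m'\rho_1^m,\qquad e^{2K}|\partial^\alpha\mathcal N^\lambda|\le C_\alpha\lambda.\tag{7}$$

## 5. Solving with an exponentially small remainder

Let $N\ge2n+7$ be a constant, to be fixed in Lemma 7. Call a weight $\phi$ *admissible* if $\mathcal L_{\phi+N\log\rho}\ge0$. Put $\phi_q=\phi+\frac q2\log\rho$ and define
$$T_\phi=e^{\phi_{q+1}}De^{-\phi_q}=\rho^{1/2}D_{\phi_q}\quad\text{on $q$-forms}.$$
Then $T_\phi^*=e^{-\phi_{q-1}}D^*e^{\phi_q}$ on $q$-forms, and $T_\phi^*=0$ on 0-forms.

For $\gamma,\delta>0$ we use the functions
$$w=\frac\rho{\rho+\gamma},\qquad\eta=\chi(\rho/\delta-2),\qquad\zeta=w\eta\in C_c^\infty(\Omega).$$
They satisfy $0\le dw/d\rho\le w/\rho$ and $|\nabla\eta|\le C/\rho$. Also, $w|\nabla\eta|$ is bounded by $C/\gamma$ and supported in $\{\rho\le2\delta\}$. Hence
$$\big\|\,w|\nabla\eta|\,v\big\|\to0\quad\text{as }\delta\to0,\qquad\text{for fixed }\gamma\text{ and }v\in L^2.\tag{8}$$

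**Lemma 7.** *If $N$ is large enough, depending only on $n$, the following holds. Let $A$ be small, $\phi$ admissible and $T=T_\phi$. If $v$ is a smooth form of degree $q\le2$ with $v,Tv,T^*v\in L^2$, then*
$$\|v\|+2\|\rho^{-1/2}\sigma(\rho)v\|\le\|Tv\|+\|T^*v\|.$$

*Proof.* Put $y=\rho^{1/2}\zeta v$ and $\phi'=\phi_{q-1}-\log w$. Then
$$D_{\phi'}^*y=wT^*(\eta v),\qquad D_{\phi'}y=wT(\eta v)+\sigma\big(\log(\rho w^2)\big)y .$$
The last term is bounded pointwise by $3|\sigma(\rho)y|/\rho$.

Since $-\log w$ is a convex increasing function of $-\rho$, we have $\mathcal L_{\phi'}\ge(N-1)\mathcal L_{-\log\rho}$. Write $I=\|\rho^{-1/2}\sigma(\rho)\zeta v\|$. Lemma 6 and (6) give
$$(N-1)\big(\tfrac18\|\zeta v\|^2+2I^2\big)\le4\|wT(\eta v)\|^2+2\|wT^*(\eta v)\|^2+36I^2+C\|\zeta v\|^2 .$$
For large $N$ this implies $\|\zeta v\|+2I\le\|wT(\eta v)\|+\|wT^*(\eta v)\|$. Let $\delta\to0$ using (8), and then let $\gamma\to0$. ∎

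Fix this $N$ and put $\Phi=-N\log\rho+K$. For $\tau\ge1$ and $c\in\mathbb R$ define
$$\theta=\beta(\tau(\psi-c)),\qquad T=T_{\Phi+\theta},\qquad S=T_{\Phi+2\theta}=e^\theta Te^{-\theta},\qquad R=e^\theta T^2 .$$
The function $\theta$ is nonnegative and bounded. Both weights are admissible by (4), (5) and (7). **The constants below are also independent of $\tau$ and $c$.** We measure non-integrability by
$$\varepsilon=\sup_\Omega\ e^\theta\Big(|\nabla\mathcal N|+\big(\rho_1^{-1}+|\nabla\theta|\big)|\mathcal N|\Big).\tag{9}$$

**Lemma 8.** *For $v$ as in Lemma 7, $\|Rv\|\le C\varepsilon(\|Tv\|+\|T^*v\|)$.*

*Proof.* Let $\phi=\Phi+\theta$. By (7), $\rho|\nabla\phi_q|\le C(\rho_1^{-1}+|\nabla\theta|)$. Hence every component $a$ of $\rho e^\theta\mathcal N$ satisfies
$$|a|/\rho+|\nabla a|+|a||\nabla\phi_q|\le C\varepsilon .$$
Since $R=\rho e^\theta e^{\phi_q}D^2e^{-\phi_q}$, identity (1) gives $|Rv|\le C\sum_a|a\nabla v|+C\varepsilon|v|$. Applying (3) to $y=a\eta v$ gives
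$$\|a\eta\nabla v\|\le C\varepsilon(\|Tv\|+\|T^*v\|+\|v\|).$$
Let $\delta\to0$ and use Lemma 7. ∎

The next proposition replaces the missing homotopy formula.

**Proposition 9.** *There is $\varepsilon_1>0$ with the following property. Suppose $A$ is small and $\varepsilon\le\varepsilon_1$. Let $f$ be a smooth 2-form such that $f$ and $f':=e^\theta Tf$ lie in $L^2$. Then there are smooth forms $h,u,g$, of degrees $0,1,2$, with*
$$\begin{gathered}Tu=f-e^{-\theta}g,\qquad T^*u=h,\\ Sg=f'-Ru,\qquad S^*g=e^{-\theta}Th,\qquad T^*Th=R^*g,\end{gathered}\tag{10}$$
$$\|u\|+\|g\|+\|h\|+\|Th\|\le C(\|f\|+\|f'\|).\tag{11}$$

*Proof.* **Existence.** Complete the compactly supported smooth 1-forms in the norm $(\|e^\theta Tu\|^2+\|T^*u\|^2)^{1/2}$. By Lemma 7 this norm controls $\|u\|$. Since $\theta$ is bounded, $e^\theta f\in L^2$. So the functional
$$\|e^\theta(f-Tu)\|^2+\|T^*u\|^2$$
has a minimizer $u$ in the completion. It solves $T^*e^{2\theta}Tu+TT^*u=T^*e^{2\theta}f$. This system is elliptic with smooth coefficients, so $u$ is smooth in $\Omega$.

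Put $g=e^\theta(f-Tu)$ and $h=T^*u$. Both lie in $L^2$. The Euler–Lagrange equation reads $T^*(e^\theta g)=Th$, which is the fourth equation of (10). Applying $T^*$ gives the fifth. Applying $e^\theta T$ to the first gives the third.

**Estimate of $h$.** Let $y=[T,\zeta]h=\rho^{1/2}\sigma(\zeta)h$. Then
$$\zeta Th=T(\zeta h)-y,\qquad T(\zeta^2h)=\zeta\big(T(\zeta h)+y\big).$$
By the fifth equation and Lemma 8,
$$\|T(\zeta h)\|^2-\|y\|^2=\operatorname{Re}\big(Th,T(\zeta^2h)\big)=\operatorname{Re}\big(g,R(\zeta^2h)\big)\le C\varepsilon\|g\|\big(\|T(\zeta h)\|+\|y\|\big).$$
Thus $\|T(\zeta h)\|\le\|y\|+C\varepsilon\|g\|$. On the other hand, (8) and Lemma 7 give, as $\delta\to0$,
$$\|y\|\le\|\rho^{-1/2}\sigma(\rho)\zeta h\|+o(1)\le\tfrac12\|T(\zeta h)\|+o(1).$$
Let $\delta\to0$ and then $\gamma\to0$. Fatou's lemma and Lemma 7 yield
$$\|h\|\le\|Th\|\le C\varepsilon\|g\|.$$

**Estimates of $u$ and $g$.** Lemmas 7 and 8 give
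$$\|u\|\le\|f\|+\|g\|+\|h\|,\qquad\|Ru\|\le C\varepsilon(\|f\|+\|g\|+\|h\|).$$
In particular $Sg$ and $S^*g$ lie in $L^2$. Lemma 7 for $S$ now gives
$$\|g\|\le\|f'\|+\|Ru\|+\|Th\|\le\|f'\|+C\varepsilon(\|f\|+\|g\|).$$
For small $\varepsilon_1$ the last term in $\|g\|$ is absorbed, and (11) follows. ∎

## 6. Higher derivatives

Put $\mu=\rho^2$. Fix $c'>0$ so small that each ball $B(x,2c'\mu(x))$ lies in $\Omega$ and $\rho$ is comparable to $\rho(x)$ on it. Write $a^x(y)=a(x+c'\mu(x)y)$ for $y$ in the unit ball $\mathbb B\subset\mathbb R^{2n}$. For integers $j\ge0$ define
$$\|v\|_j=\sum_{|\alpha|\le j}\|\mu^{|\alpha|}\partial^\alpha v\|,\qquad|a|_j=\sup_{x\in\Omega}\|a^x\|_{H^j(\mathbb B)} .$$

Choose balls $B(x_i,c'\mu(x_i))$ with bounded overlap whose concentric halves cover $\Omega$. Then $\|v\|_j^2$ is comparable to $\sum_i\mu(x_i)^{2n}\|v^{x_i}\|^2_{H^j}$, with the local norms taken on either $\mathbb B$ or $\frac12\mathbb B$. The Sobolev embedding and multiplication theorems give, for $m\ge\max(j,n+1)$,
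$$\begin{gathered}\|av\|_j\le C|a|_m\|v\|_j,\qquad|ab|_j\le C|a|_m|b|_j,\\ |\mu^nv|_j\le C\|v\|_j,\qquad\mu^{|\alpha|}|\partial^\alpha a|\le C|a|_{|\alpha|+n+1}.\end{gathered}\tag{12}$$

The letter $p$ will denote exponents that depend only on $n$ and the order of the norms. Call $a$ a *multiplier* if $|a|_j\le C_j\tau^{p}$ for every $j$. We use two families of multipliers.

- The functions $\rho^t$ $(t\ge0)$, $e^{-K}$, $\mu\nabla\Phi$, $\mu\nabla\log\rho$ and $\nabla\psi$ are multipliers with $p=0$.
- The functions $\nabla\theta$, $e^{-\theta}$ and $\Gamma(\tau(\psi-c))$ are multipliers, for any fixed $\Gamma$ that is bounded with all its derivatives.

We also use the interior estimate for a possibly overdetermined elliptic operator $P=\sum_{|\alpha|=m}p_\alpha\partial^\alpha$ with coefficients in $H^s(\mathbb B)$, $s\ge n+2$. For smooth $v$ and $0\le j\le s$,
$$\|v\|_{H^{j+m}(\frac12\mathbb B)}\le C\big(\|Pv\|_{H^j(\mathbb B)}+\|v\|_{H^{j+m-1}(\mathbb B)}\big).\tag{13}$$
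Here $C$ depends on $s$, the ellipticity constant and the $H^s$ norms of the coefficients. The case $j=0$ is classical. The others follow by differentiating, since $H^{s-i}\cdot H^{i-1}\subset L^2$ for $1\le i\le s$.

**Proposition 10.** *In Proposition 9, put $F_j=\|f\|_j+\|f'\|_j$. Let $s\ge s_0:=n+3$ and suppose $|A|_s+|e^\theta\mathcal N|_{s-1}\le\Lambda$. Then, with $C=C(s,\Lambda)$,*
$$\|u\|_s\le C\tau^pF_{s-1},$$
$$\|u\|_{s+1}+\|g\|_s\le C\tau^p\Big(F_s+\big(|A|_{s+1}+|e^\theta\mathcal N|_s\big)F_{s-1}\Big).$$

*Proof.* Multiply the first four equations of (10) by $\rho^{3/2}$ and the fifth by $\rho^3$. Express the operators through the derivatives $\mu\partial$. Their coefficients have the following structure.

- In $\rho^{3/2}T$, $\rho^{3/2}T^*$, $\rho^{3/2}S$ and $\rho^{3/2}S^*$, the principal coefficients are affine in $A,\bar A$ and independent of the weights. The coefficients of order zero are affine in $A,\mu\nabla A$ and their conjugates, with multipliers as coefficients.
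- The operator $\rho^3T^*T$ is a composition of two operators of this kind. Its coefficients involve at most two derivatives of $A$.
- By (1), $\rho^{3/2}R$ and $\rho^{3/2}R^*$ have order one. Their coefficients are linear in $e^\theta\mathcal N$, $\mu\nabla(e^\theta\mathcal N)$ and their conjugates, with multipliers as coefficients.

After rescaling to $\mathbb B$, the principal parts of $(T,T^*)$, of $(S,S^*)$, and of $T^*T$ on 0-forms are uniformly elliptic. Move all lower order terms to the right, apply (13), and sum over the covering using (12).

Write $\lesssim$ for $\le C(s,\Lambda)\tau^p$. Put $E_j=1$ for $j<s$, and $E_s=1+|A|_{s+1}+|e^\theta\mathcal N|_s$. Since $s-2\ge n+1$, we obtain
$$\begin{aligned}
\|h\|_j&\lesssim\|g\|_{j-1}+\|h\|_{j-1}+\|Th\|&&(1\le j\le s),\\
\|g\|_j&\lesssim\|f'\|_{j-1}+E_j\|u\|_j+\|h\|_j+\|g\|_{j-1}&&(1\le j\le s),\\
\|u\|_{j+1}&\lesssim\|f\|_j+\|g\|_j+\|h\|_j+E_j\|u\|_j&&(0\le j\le s).
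\end{aligned}$$
The first line uses the ellipticity of $T$ on 0-forms when $j=1$, and the fifth equation when $j\ge2$.

Let $U_j=\|u\|_{j+1}+\|g\|_j+\|h\|_j$. Using (11) and the three lines in order, we get $U_0\lesssim F_0$ and $U_j\lesssim F_j+E_jU_{j-1}$. Hence $U_{s-1}\lesssim F_{s-1}$ and $U_s\lesssim F_s+E_sF_{s-1}$. ∎

## 7. The iteration

Let $\tau_0$ be large. For $\nu\ge0$ put
$$\tau_\nu=2^\nu\tau_0,\qquad c_{-1}=0,\qquad c_\nu=c_{\nu-1}+\tau_\nu^{-1/2}.$$
We require $1/\tau_0\le c_*/2$ and $c_\infty:=\lim c_\nu<c_*$.

We construct smooth 1-forms $b_\nu$ and 2-forms $G_\nu$ on $\Omega$. Writing
$$B_\nu=\rho^{-1/2}e^{-\Phi}b_\nu,\qquad A_\nu=A^\lambda+B_\nu,\qquad\mathcal N_\nu=\mathcal N(A_\nu),$$
they will satisfy
$$\rho e^\Phi\mathcal N_\nu=e^{-\tau_\nu(\psi-c_{\nu-1})}G_\nu\quad\text{on }\{\psi\ge c_{\nu-1}\},\tag{14}$$
$$\|G_\nu\|_{s_0}\le1,\qquad\|b_\nu\|_{s_0+1}\le\sum_{0\le i<\nu}\tau_i^{-1}\le2/\tau_0\le1.\tag{15}$$
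We will choose $\tau_0$ first, independently of $\lambda$, and then $\lambda$.

### The start

Take $b_0=0$ and $G_0=\chi(\tau_0\psi)e^{\tau_0\psi}\rho e^\Phi\mathcal N^\lambda$. On the support of $G_0$, $\rho$ is comparable to $\rho_1$, so $e^\Phi\le Ce^{2K}$. By (7), $\|G_0\|_s\le C(s,\tau_0)\lambda$ for every $s$. Thus (14) and (15) hold for $\nu=0$ when $\lambda$ is small.

### The data at step $\nu$

Assume (14) and (15). We use Sections 5 and 6 with $A=A_\nu$, $\tau=\tau_\nu$ and $c=c_\nu$. Write $t=\tau(\psi-c_\nu)$, so that
$$\theta=\beta(t),\qquad\tau(\psi-c_{\nu-1})=t+\sqrt\tau .$$

Define $f=\rho e^{\Phi+\theta}\chi(t)\mathcal N_\nu$. Its support lies in $\{\psi\ge c_{\nu-1}\}$. We have $D\mathcal N_\nu=0$, and $\theta=0$ wherever $\chi'(t)\ne0$. So (14) gives
$$f=e^{-\sqrt\tau}\,\chi(t)e^{\beta(t)-t}\,G_\nu,\qquad f'=\tau e^{-\sqrt\tau}\,\chi'(t)e^{-t}\,\rho^{1/2}\sigma(\psi)G_\nu .$$
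Both functions of $t$ here are bounded with all their derivatives. Therefore, for $s\ge s_0$ and $j\le s$,
$$F_j\le C_s\tau^pe^{-\sqrt\tau}(1+|A_\nu|_s)\|G_\nu\|_j.\tag{16}$$

Since $B_\nu=\rho^{N-1/2}e^{-K}b_\nu$ and $N\ge2n+7$, (12) gives $|\mu^{-3}B_\nu|_j\le C_j\|b_\nu\|_j$. In particular,
$$|A_\nu|_j\le C_j(1+\|b_\nu\|_j),\qquad|\partial^\alpha B_\nu|\le C\mu/\tau_0\quad(|\alpha|\le2).\tag{17}$$

By (2), and because $\chi(t)=1$ wherever $\theta\ne0$,
$$\mathcal N_\nu=\mathcal N^\lambda+D_{A^\lambda}B_\nu+Q(B_\nu),\qquad e^\theta\mathcal N_\nu=\mathcal N_\nu+(1-e^{-\theta})\rho^{N-1}e^{-K}f .$$
Hence, for $j\ge n+1$,
$$|e^\theta\mathcal N_\nu|_j\le C_j(1+\|b_\nu\|_j)(1+\|b_\nu\|_{j+1})+C_j\tau^pF_j.\tag{18}$$

### The smallness hypotheses

By (17), $A_\nu$ is small if $\lambda$ and $1/\tau_0$ are small. We bound the expression in (9) separately on two regions.

- On $\{t\le0\}$, both $\theta$ and $\nabla\theta$ vanish. By (7), (17) and the formula for $\mathcal N_\nu$, the expression is at most $C(\lambda+1/\tau_0)$.
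- On $\{t>0\}$ we have $e^\theta\mathcal N_\nu=\rho^{N-1}e^{-K}f$. By (12) and (15)–(17), the expression is at most $C\tau\|f\|_{s_0}\le C\tau^pe^{-\sqrt\tau}$.

So $\varepsilon\le\varepsilon_1$ once $\tau_0$ is large and $\lambda$ is small, uniformly in $\nu$.

### The correction

Let $u,g$ be given by Proposition 9. Put
$$b_{\nu+1}=b_\nu-e^{-\theta}u,\qquad\xi=\rho^{-1/2}e^{-\Phi-\theta}u,$$
so that $A_{\nu+1}=A_\nu-\xi$. The first equation of (10) says
$$\chi(t)\mathcal N_\nu-D\xi=\rho^{-1}e^{-\Phi-2\theta}g .$$
By (2), and since $\tau_{\nu+1}(\psi-c_\nu)=2t$, equation (14) holds at step $\nu+1$ with
$$G_{\nu+1}=\chi(t)e^{2t-2\beta(t)}\Big(g+\rho e^{\Phi+2\theta}Q(\xi)\Big).$$

The first factor is a multiplier. Each component of $\rho e^{\Phi+2\theta}Q(\xi)$ is a sum of terms
$$\pm\big(e^{-\Phi}\mu^{-1}u^a\big)\Big(\mu\partial u^b-u^b\,\mu\partial\big(\Phi+\theta+\tfrac12\log\rho\big)\Big),$$
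where $u^a,u^b$ are components of $u$. By (12), $|e^{-\Phi}\mu^{-1}u|_s\le C_s\|u\|_s$. Thus
$$\|G_{\nu+1}\|_s\le C_s\tau^p\big(\|g\|_s+\|u\|_s\|u\|_{s+1}\big).\tag{19}$$

Now let $s\ge s_0$ and suppose $\|b_\nu\|_s+\|G_\nu\|_{s-1}\le\Lambda$. By (16)–(18), the norms $|A_\nu|_s$ and $|e^\theta\mathcal N_\nu|_{s-1}$ are at most $C(s,\Lambda)$, and $F_{s-1}\le C(s,\Lambda)\tau^pe^{-\sqrt\tau}$. Proposition 10 then shows that $\|u\|_s\le C(s,\Lambda)$. Its second estimate, combined with (16)–(19), gives
$$\|b_{\nu+1}-b_\nu\|_{s+1}+\|G_{\nu+1}\|_s\le C(s,\Lambda)\,\tau_\nu^{p}e^{-\sqrt{\tau_\nu}}\big(1+\|b_\nu\|_{s+1}+\|G_\nu\|_s\big).\tag{20}$$

Take $s=s_0$ and $\Lambda=2$. Choose $\tau_0$ so large that the earlier requirements hold and
$$3C(s_0,2)\,\tau^pe^{-\sqrt\tau}\le1/\tau\qquad\text{for all }\tau\ge\tau_0 .$$
Then fix $\lambda$ small enough for the start and for the smallness hypotheses. Estimate (20) gives (15) at step $\nu+1$. The construction therefore continues for all $\nu$.

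### Convergence

Put $y_\nu(s)=1+\|b_\nu\|_{s+1}+\|G_\nu\|_s$. We claim that $\sup_\nu y_\nu(s)<\infty$ for every $s\ge s_0$. For $s=s_0$ this is (15).

If the claim holds for $s-1$, then (20) applies with $\Lambda$ independent of $\nu$. It gives
$$y_{\nu+1}(s)\le\big(1+C\tau_\nu^pe^{-\sqrt{\tau_\nu}}\big)y_\nu(s).$$
The product of these factors converges, and $y_0(s)<\infty$. This proves the claim.

By (20) again, $b_\nu$ converges in every norm $\|\cdot\|_s$ to a smooth form $b$. Put $B=\rho^{N-1/2}e^{-K}b$. Then $A_\nu\to A^\lambda+B$ in $C^\infty_{\rm loc}(\Omega)$. The $G_\nu$ are locally uniformly bounded, so (14) implies
$$\mathcal N(A^\lambda+B)=0\quad\text{on }\Omega\cap\{\psi>c_\infty\}.$$
Since $\psi(0)=c_*>c_\infty$, this set contains all points of $\{r^\lambda>0\}$ near $0$.

Finally, (7) and (12) give $|\partial^\alpha B|\le C_\alpha\rho^{-2|\alpha|}e^{-K}$. Near $0$, $\rho$ is comparable to $\rho_1$, and $e^{-K}=O(\rho_1^m)$ for every $m$. Hence $B$, extended by zero to $\{r^\lambda\le0\}$, is smooth near $0$.

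The small form $A^\lambda+B$ thus defines a smooth almost complex structure near $0$. It equals the given structure on $\{r^\lambda\le0\}$, and its Nijenhuis tensor vanishes on $\{r^\lambda\ge0\}$. Undoing the dilation proves Theorem 3. ∎
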